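\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\def\BQ{\mathbb Q}\def\kk{\Bbbk}\def\LG{\mathrm{LG}}
\def\CA{\mathcal A}\def\CB{\mathcal B}\def\CD{\mathcal D}\def\CE{\mathcal E}
\def\CH{\mathcal H}\def\CM{\mathcal M}\def\CO{\mathcal O}\def\CP{\mathcal P}
\def\Hom{\operatorname{Hom}}\def\ev{\operatorname{ev}}\def\Kos{\mathrm{Kos}}
\def\fb{\mathsf b}\def\fE{\mathsf E}\def\fI{\mathsf I}\def\fF{\mathsf F}\def\Kac{\mathsf K}
\def\bm{\mathbf m}\def\bj{\mathbf j}\def\ve{\varepsilon}
\def\tu{\tau_\uparrow}\def\td{\tau_\downarrow}\def\tH{\widetilde{\CH}}

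\begin{document}

\title{A categorification of the Links--Gould invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Links--Gould invariant is the two-variable link polynomial of the quantum supergroup $U_q\mathfrak{gl}(2|1)$. We construct a finite-dimensional triply graded link homology which categorifies it, with both of its variables, and we do the same for $U_q\mathfrak{gl}(N|1)$ for every $N$. The construction uses singular Soergel bimodules in which the strands carry polynomials that are not monic, which provides the third grading, and matrix factorizations, which provide the cups and the caps. We compute the homology of all two-bridge knots: it lies on one diagonal, and its dimension is the $N$-th power of the determinant.
\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

Links and Gould \cite{LG92} used the four-dimensional representations of $U_q\mathfrak{gl}(2|1)$ to attach a Laurent polynomial $\LG(L;t_0,t_1)$ to every oriented link $L$. With $t_0=sq$ and $t_1=s^{-1}q$, it is the case $N=2$ of a family $\LG^{N,1}(L;s,q)$, defined by the $2^N$-dimensional Kac modules of $U_q\mathfrak{gl}(N|1)$ \cite{DW01}. The first member of the family is the Alexander polynomial $\Delta_L(s)$, and by \cite{KPM}
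\begin{equation}\label{eq.alex}
   \LG^{N,1}(L;s,1)=\Delta_L(s)^N .
\end{equation}
The resemblance goes further. The degree of $\LG$ in $s$ bounds the genus \cite{KT}, its top coefficient is a monomial for fibered links \cite{LNvdV}, and its coefficients alternate for alternating links \cite{HK}. For the Alexander polynomial, each of these facts reflects a property of a homology theory, knot Floer homology \cite{OS04,Ras03}.

\subsection*{The question}
Is $\LG$ also the Euler characteristic of a link homology? Chrisman, Harper, Kohli and Tahar end their study of the models of $\LG$ with this problem \cite{CHKT}. They ask for a theory with three gradings, and their state sum leads them to predict that its rank on an alternating knot is the square of the determinant. Garoufalidis and Yu name categorification as a goal of their skein theory for $\mathfrak{sl}(2|1)$ \cite{GY}.

There are two difficulties. The variable $s$ is the continuous parameter of a family of representations, and it has to become a grading. Moreover these representations have quantum dimension zero, and one has to categorify their duality. We answer the question for every $N$.

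\subsection*{Results}
The homology is defined in Section~\ref{sec.curved} from a plat presentation. Like the polynomial, it is computed after one component has been cut open, so links come with a marked component. For knots this is no additional data.

\begin{theorem}\label{thm.main}
Let $N\ge1$ and let $L\subset S^3$ be an oriented link with $\mu$ components, one of which is marked. The triply graded rational vector space $\CH_N(L)=\bigoplus\CH_N^{i,a,b}(L)$ of Definition~\ref{def.homology} is finite-dimensional, its isomorphism class is an isotopy invariant, and
\[
   \sum_{i,a,b}(-1)^is^aq^b\dim\CH_N^{i,a,b}(L)=\LG^{N,1}(L;s,q)\,\prod_{r=0}^{N-1}\bigl(1-sq^{N-1-2r}\bigr)^{\mu-1}.
\]
In particular, for a knot $K$ the graded Euler characteristic of $\CH_2(K)$ is $\LG(K;sq,s^{-1}q)$.
\end{theorem}

The product is the counterpart of the factor $(1-s)^{\mu-1}$ which occurs in the knot Floer homology of links. The second result computes the homology for two families.

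\begin{theorem}\label{thm.examples}
Let $N\ge1$.
\begin{enumerate}
\item For a two-bridge knot $K$ there is an integer $e$, read off an alternating plat, such that $\CH_N^{i,a,b}(K)=0$ unless $i+a=e$. Hence
\[
   \sum_{i,a,b}h^is^aq^b\dim\CH_N^{i,a,b}(K)=(-h)^e\,\LG^{N,1}(K;-s/h,q),
\]
and $\dim\CH_N(K)=|\Delta_K(-1)|^N$.
\item Adding to $L$ an unmarked split unknot multiplies the dimension of $\CH_N(L)$ by $2^N$.
\end{enumerate}
\end{theorem}

Part (i) confirms the prediction of \cite{CHKT} for two-bridge knots. By (ii) the homology is a stronger invariant than the polynomial, which vanishes on all split links.

\emph{The trefoil.} For the right-handed trefoil $e=N$. For $N=1$ the Poincar\'e polynomial is $s+h+h^2s^{-1}$, which is that of knot Floer homology with the Maslov grading reversed. For $N=2$ it is
\[
   t_0^2+h\,(t_0+t_0^2t_1)+h^2(1+2t_0t_1)+h^3(t_1+t_0t_1^2)+h^4t_1^2 .
\]

\emph{The method.} For an integral parameter $k$, the Kac module is the $k$-th exterior power of the vector representation. Its tensor products are governed by singular Soergel bimodules, in which a strand carries a monic polynomial $P$ of degree $k$. The bimodules which we need are cut out by conditions of the form ``$Q$ divides $P$''. These conditions still make sense when $P$ is not monic, and they are then homogeneous in the coefficients of $P$. This is the missing grading. The usual complex of a crossing is not homogeneous for it, but the functor which it induces is a projection onto a subcategory, and this description is homogeneous.

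A cup with strands $U$ and $V$ is a divisor of degree $N$ of the product $UV$, regarded as a matrix factorization of the coefficient of $z^{N-1}$ in $UV$. This potential removes the configurations in which the two strands carry fewer than $N$ roots. As a result, other strands can pass through a cup.

\emph{Earlier work.} Our model for $N=1$ is the bordered theory of Ozsv\'ath and Szab\'o \cite{OS18,OS19}, whose algebras were related by Lauda and Manion \cite{LM} to the Soergel modules of Sartori \cite{Sar}. Our potential is the curvature of \cite{OS19}, with each variable replaced by a polynomial modulo $z^N$. In higher rank, Khovanov and Sussan categorified the positive half of $U_q\mathfrak{gl}(N|1)$ \cite{KS}, and Oblomkov and Rozansky defined doubly graded homologies for the vector representation of $\mathfrak{gl}(m|n)$ \cite{OR}. Aganagic, LePage and Rap\v c\'ak describe a Floer-theoretic framework for superalgebras and work it out for $\mathfrak{gl}(1|1)$ \cite{ALR}. Braid actions in which a highest weight is a grading exist for the Verma modules of $\mathfrak{sl}_2$ \cite{DN,Gui}. None of these works categorifies the two-variable invariant.

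Several other ideas are borrowed. The description of $\LG^{N,1}$ by exterior powers comes from \cite{GP,QS}. The evaluation of Section~\ref{ssec.ev} is the one by which skew Howe duality produces $\mathfrak{gl}_N$ homology \cite{Cau}. That curvature can make crossings reversible is the link splitting phenomenon of \cite{GH}. The treatment of plats follows \cite{Bir,Big}, and the removal of superfluous exterior factors follows \cite{MOS}.

\subsection*{Conventions}
We work over $\BQ$, and $N$ is fixed. Degrees are written as monomials, and a monomial in front of a module is a shift: it multiplies the graded dimension. The symbol $\Hom$ includes the homogeneous maps of all degrees. Tensor products of complexes and specializations of their variables are derived. We normalize $\LG^{N,1}$ to be $1$ on the unknot, with the $R$-matrix whose eigenvalues are
\begin{equation}\label{eq.eigen}
   (-1)^j\,(sq^{N-1})^{N/2-j}\,q^{j(j-1)}\qquad(0\le j\le N).
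\end{equation}
For $N=2$ these are $t_0,-1,t_1$, as in \cite{CHKT}.

\subsection*{Structure of the paper}
Section~\ref{sec.soergel} introduces the modules, and Section~\ref{sec.functors} the functors which act on them. Section~\ref{sec.curved} defines the homology. Section~\ref{sec.invariance} proves its invariance and Section~\ref{sec.euler} computes its Euler characteristic, which completes the proof of Theorem~\ref{thm.main}. Section~\ref{sec.examples} proves Theorem~\ref{thm.examples}.

\section{Divisors and singular Soergel bimodules}\label{sec.soergel}

This section defines modules which carry one grading for each strand. It then shows that questions of exactness about them reduce to the theory of singular Soergel bimodules.

\subsection{Labels and basic modules}
A \emph{label} is a polynomial $P=\sum_{r=0}^{k_P}p_rz^r$ whose coefficients are indeterminates. Given a finite set of labels, $S$ is the polynomial ring in all their coefficients. We put
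\[
   \deg z=q^2,\qquad \deg p_r=\tau_P\,q^{-2r},
\]
with a separate variable $\tau_P$ for each label. The exponent of $\tau_P$ is the \emph{$P$-degree}. The integers $k_P$ are at least the degrees of all the divisors which occur.

For a composition $\bm=(m_1,\dots,m_n)$ of $m$, with zero parts allowed, let $R^{\bm}$ be the polynomial ring in the coefficients of monic homogeneous polynomials $Q_1,\dots,Q_n$ in $z$, of degrees $m_1,\dots,m_n$. We always write $Q$ for their product and $\kk=R^{(m)}$ for the ring of its coefficients. For $F$ monic, the condition $F\mid G$ means that the coefficients of the remainder of $G$ modulo $F$ vanish. We write $\CO\{\cdots\}$ for the quotient of the ambient polynomial ring by a list of such conditions.

Let $g\ge0$ and $m=gN$, and write $(N^g)=(N,\dots,N)$. Let $\CM^g$ be the category of finitely generated graded $S\otimes R^{(N^g)}$-modules on which $Q$ divides the product of all the labels.

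\begin{definition}
Let $\pi=(P_1,\dots,P_n)$ be an order of the labels. For a composition $\bm$ of $m$ with $n$ parts put
\[
   X_{\bm}=(S\otimes R^{\bm})\big/\bigl(Q_1\cdots Q_i\mid P_1\cdots P_i\ \text{ for }1\le i\le n\bigr).
\]
The \emph{basic modules} for $\pi$ are the modules $X_{\bm}B=X_{\bm}\otimes_{R^{\bm}}B$, where $B$ is a singular Soergel $(R^{\bm},R^{(N^g)})$-bimodule. The full additive subcategory of $\CM^g$ generated by their shifts is denoted by $\CP^g_\pi$.
\end{definition}

\subsection{The monic specialization}
Divide every label by $Q$, and let $\bar S\subset S\otimes\kk$ be the subring generated by $\kk$ and by the coefficients of the remainders. Then $S\otimes\kk$ is a polynomial ring over $\bar S$ in the coefficients of the quotients, among which are the leading coefficients of the labels. Divisibility by factors of $Q$ only involves the remainders. So the modules and the natural maps used in this paper come from $\bar S$ by extension of scalars, and so do the spaces of homomorphisms.

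This has two consequences. Raising $k_P$ only adjoins free variables. And to decide whether one of our maps is a quasi-isomorphism, we may set the leading coefficient of every label equal to $1$, which sets $\tau_P=q^{2k_P}$. We call this the \emph{monic specialization}. It forgets the new gradings, but we use it to test maps which are already homogeneous for them.

In the monic specialization $S=R^{\mathbf k}$, where $\mathbf k=(k_{P_1},\dots,k_{P_n})$ has sum $d$. The objects of $\CM^g$ become bimodules over $R^{\mathbf k}$ and $R^{(N^g,d-m)}$, the last polynomial being $P_1\cdots P_n/Q$. The module $X_{\bm}$ becomes a singular Soergel bimodule, since it is given by the successive factorizations $P_1=Q_1G_1$ and $G_{i-1}P_i=Q_iG_i$.

We recall what we need from Williamson \cite{Wil}. A double coset $p$ of two Young subgroups is a matrix of nonnegative integers with given row and column sums. We have $p\le p'$ if every upper left corner sum of $p$ is at least that of $p'$. The standard bimodule $R_p$ is the ring generated by one monic polynomial for each entry of $p$. A \emph{flag} of a bimodule (a nabla flag in \cite{Wil}) is a finite filtration by supports, in which smaller cosets come first and whose quotients are sums of shifts of standard bimodules.
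\begin{itemize}
\item[(W1)] Singular Soergel bimodules have flags, and tensoring with them preserves the existence of a flag. There is one indecomposable $B_p$ for each $p$. Its flag contains $R_p$ once, and otherwise only smaller cosets.
\item[(W2)] If $B$ is a singular Soergel bimodule, $\Hom(B,-)$ is exact on the steps of a flag. Indeed, the formula of \cite{Wil} for the graded dimension of $\Hom(B,M)$ is additive in $M$.
\item[(W3)] A singular Soergel bimodule $B$ has a left and a right adjoint, which agree up to a shift. We write $B^\vee$ for the right adjoint.
\end{itemize}

In our situation let $\bj(p)=(j_1,\dots,j_n)$, where $j_i$ is the number of roots of $Q$ which $p$ places on $P_i$. Then $p\le p'$ implies $\bj(p)\trianglerighteq\bj(p')$ in the dominance order.

\begin{lemma}\label{lem.all}
In the monic specialization, $B_p$ is a summand of a shift of a basic module $X_{\bj(p)}B$.
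\end{lemma}
\begin{proof}
Let $\bm=\bj(p)$, and let $B$ be the indecomposable bimodule of the matrix $p$ without its last column. The support of $X_{\bm}B$ contains $p$, and every coset $p'$ in it has $\bj(p')\trianglerighteq\bm$. If moreover $p'\ge p$, then $\bj(p')=\bm$, so $p'$ comes from the support of $B$ and $p'\le p$. Thus $p$ is maximal in the support, and (W1) applies.
\end{proof}

For a bimodule $M$ let $[M]$ be the functor $\Hom(-,M)$ on singular Soergel bimodules, viewed in the derived category of such functors. A projective resolution of $[M]$ is a complex of singular Soergel bimodules, which we call a \emph{Soergel resolution} of $M$. By (W3),
\begin{equation}\label{eq.bracket}
   [BM]=B[M]\qquad\text{and}\qquad[MB]=[M]B
\end{equation}
for singular Soergel bimodules $B$. By (W1), (W2) and induction, $R_p$ has a finite Soergel resolution by the $B_{p'}$ with $p'\le p$.

\begin{lemma}\label{lem.devissage}
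Let $\Theta$ be an additive functor on bimodules which sends flags to flags. If $M$ has a flag and $C\to M$ is a Soergel resolution, then $[\Theta C]\to[\Theta M]$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
This is clear if $M$ is a singular Soergel bimodule. By (W2), both sides turn the steps of a flag into exact triangles. So the claim follows for $R_p$ by induction on $p$, using the flag of $B_p$, and then for $M$.
\end{proof}

The external products $1\boxtimes-$ and $-\boxtimes1$ with an identity bimodule are examples of such functors.

\subsection{The evaluation}\label{ssec.ev}
Let $\CB_g$ be the monoidal category of singular Soergel $(R^{(N^g)},R^{(N^g)})$-bimodules. Call a bimodule of $\CB_g$ \emph{thick} if it factors through a composition with a part larger than $N$. The following functor will prevent a strand from carrying more than $N$ roots.

\begin{lemma}\label{lem.ev}
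There is an additive monoidal functor $\ev$ from $\CB_g$ to graded vector spaces which sends the identity bimodule to $\BQ$ and the other indecomposables to $0$. It vanishes on thick bimodules, and $\ev(1\boxtimes B)=\ev(B\boxtimes1)=\ev(B)$. The class of every indecomposable other than the identity is a $\BQ(q)$-linear combination of classes of thick bimodules.
\end{lemma}
\begin{proof}
The class of $B_p$ is the Kazhdan--Lusztig element of the longest element $x$ of $p$ \cite{Wil}. We use the cells of the symmetric group \cite{Geck}. The two-sided cells are indexed by partitions and ordered by dominance, the longest element of the Young subgroup $S_\lambda$ lying in the cell $\lambda$.

Let $w$ be the longest element of $S_N^g$. Then $x\le_Lw$ and $x\le_Rw$. If $x$ is in the two-sided cell of $w$, it is therefore in its left cell and in its right cell, so $x=w$. Otherwise the cell $\lambda$ of $x$ strictly dominates $(N^g)$, which forces $\lambda_1>N$. The cells with $\lambda_1>N$ span a two-sided ideal which does not contain $w$, and which is generated over $\BQ(q)$ by the longest elements of the Young subgroups with a part larger than $N$.

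So the indecomposables other than the identity form a tensor ideal which contains the thick bimodules. The quotient by this ideal consists of the free modules over a connected graded commutative ring, and $\ev$ is the quotient functor followed by the augmentation. The external product with the identity preserves indecomposability, which gives the formulas.
\end{proof}

\section{The crossing functors}\label{sec.functors}

We now apply the evaluation to the categories of basic modules. The categories of all the orders of the labels then lie in one ambient category, and a crossing is the projection from one of them to another.

\subsection{The categories}
For a graded additive category $\mathcal C$ let $D(\mathcal C)$ be the derived dg category of contravariant functors on $\mathcal C$. The category $\CB_g$ acts on $\CM^g$ and on $\CP^g_\pi$, and it acts on graded complexes of vector spaces through $\ev$. Put
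\[
   \CA^g=D(\CM^g)\otimes_{D(\CB_g)}D(\BQ),\qquad\CD^g_\pi=D(\CP^g_\pi)\otimes_{D(\CB_g)}D(\BQ).
\]
These are graded $S$-linear dg categories, whose complexes of morphisms we denote by $\hom$.

By (W3) the monoidal category $D(\CB_g)$ is rigid. So the following general facts apply \cite[Chapter~1]{GR}. The right adjoint of a $D(\CB_g)$-linear functor which preserves compact objects is linear. Linear functors, natural maps and adjunctions pass to the tensor product. The morphisms between the images of two compact objects are obtained by applying $\ev$ to their internal Hom.

Thus $\CD^g_\pi$ is the full subcategory of $\CA^g$ generated by the basic modules, and its inclusion has an $S$-linear right adjoint
\[
   \Pi_\pi\colon\CA^g\to\CD^g_\pi .
\]
Before the evaluation and in the monic specialization, $\Pi_\pi M$ is $[M]$, by Lemma~\ref{lem.all}. For two modules $X$ and $M$,
\begin{equation}\label{eq.hom}
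   \hom(X,M)=\ev[H(X,M)],\qquad\text{where }H(X,M)=\Hom_{S\otimes\kk}(X,M).
\end{equation}
In words, one takes a Soergel resolution of the $R^{(N^g)}$-bimodule $H(X,M)$ and keeps the copies of the identity bimodule.

\begin{lemma}\label{lem.finite}
If some $m_i>N$, then $X_{\bm}B$ is zero in $\CA^g$. If $X,Y\in\CP^g_\pi$, then $\hom(X,Y)$ is a perfect complex of $S$-modules.
\end{lemma}
\begin{proof}
By adjunction, $X_{\bm}B$ is a summand of $X_{\bm}B\,(B^\vee B)$, and $B^\vee B$ is thick if some $m_i>N$.

For the second claim use the monic specialization. Then $H(X,Y)$ is the submodule of $X^\vee Y=\Hom_S(X,Y)$ supported on the cosets contained in $S_m\times S_{d-m}$. This set of cosets is closed downward. So $H(X,Y)$ has a flag, with quotients which are shifts of $R_p\otimes R^{(d-m)}$ for cosets $p$ of $S_m$. The complex $\ev[R_p]$ is finite-dimensional, and $R^{(d-m)}$ is generated by the image of $S$ once $Q=z^m$.
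\end{proof}

\subsection{The braid relations}
If $\pi'$ is obtained from $\pi$ by exchanging the labels in the positions $i$ and $i+1$, let $T_i\colon\CD^g_\pi\to\CD^g_{\pi'}$ be the restriction of $\Pi_{\pi'}$. This functor is $S$-linear and preserves all the gradings.

\begin{proposition}\label{prop.braid}
The functors $T_i$ are equivalences. If a reduced word leads from $\pi$ to $\pi'$, the corresponding composite of functors $T_i$ is the restriction of $\Pi_{\pi'}$. In particular the $T_i$ satisfy the braid relations.
\end{proposition}
\begin{proof}
The counits give a natural map from the composite to $\Pi_{\pi'}$. We may test everything before the evaluation and in the monic specialization. Reordering the labels then amounts to tensoring with the identity bimodule twisted by a permutation $w$ of the blocks of $\mathbf k$, which we denote by $R_w$. By \eqref{eq.bracket}, $\Pi_{\pi'}$ is the tensor product with $[R_w]$.

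Consider first ordinary Soergel bimodules. If $\rho$ is a simple transposition and $w\rho>w$, then $R_wB_\rho$ has a flag with submodule $q^2R_w$ and quotient $R_{w\rho}$. Hence $[R_\rho]$ is Rouquier's two-term complex, which is invertible \cite{Rou}, and $[R_w][R_\rho]\cong[R_{w\rho}]$; compare \cite{LW}.

In general let $\mathrm{Ind}$ be the induction from $R^{\mathbf k}$ to the ring of all the roots, and let $\mathrm{Res}$ be the restriction. They commute with the brackets and with the twists, and $\mathrm{Res}\,\mathrm{Ind}$ is a sum of shifts of the identity. So $\mathrm{Ind}$ detects isomorphisms, which proves the statement on reduced words. The map $\Hom(X,Y)\to\mathrm{RHom}([R_wX],[R_wY])$ is a summand of the same map for $\mathrm{Ind}\,X$ and $\mathrm{Ind}\,Y$, so it is a quasi-isomorphism. Finally every $Y$ is a summand of $\mathrm{Res}\,\mathrm{Ind}\,Y=[R_w]\,\mathrm{Res}\,[R_w]^{-1}\mathrm{Ind}\,Y$.
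\end{proof}

We let $T_i$ represent the \emph{negative} generator $\sigma_i^{-1}$. A braid $\beta$ with labeled strands, with the order $\pi$ at the bottom and $\pi'$ at the top, thus gives an equivalence $\Phi_\beta\colon\CD^g_\pi\to\CD^g_{\pi'}$.

\subsection{Adding strands}
We use four operations on modules.
\begin{itemize}
\item $\fb$ substitutes the product of two consecutive new labels for a label $P$.
\item $\iota$ adds a new last label, by extension of scalars.
\item $\fE\colon\CM^g\to\CM^{g+1}$ adjoins a last monic polynomial of degree $N$, and imposes that the new $Q$ divides the product of the labels.
\item $\fI\colon\CM^g\to\CM^{g+1}$ adds a new first label $P$ and a first monic polynomial $Q_0$ of degree $N$, by $\fI M=\CO\{Q_0\mid P\}\otimes M$.
\end{itemize}
By Lemma~\ref{lem.ev} they pass to the categories $\CA^g$. The first three send basic modules to basic modules, and $\fb$ commutes with $\iota$ and $\fE$. The letter $\CE$ will denote a composite of operations $\iota$ and $\fE$.

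\begin{proposition}\label{prop.operations}
\begin{enumerate}
\item The functors $\fb$, $\iota$ and $\fE$ commute with the crossings, a crossing of $P$ being replaced under $\fb$ by a crossing of the pair. The crossing of the two strands of the pair fixes $\fb X$.
\item The complex $\hom(\fb X,\fb Y)$ is obtained from $\hom(X,Y)$ by extension of scalars.
\item For compact $X$, the left module $\hom(\fb X,\CE-)$ is induced along $\fb$ from the left module $\hom(X,\CE-)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We test the natural maps in the monic specialization. There $\fb$ and $\fE$ are tensor products with singular Soergel bimodules, so they commute with the projections by \eqref{eq.bracket}. The functor $\iota$ sends flags to flags, and by (W1) a basic module for one order has a flag for every order. So Lemma~\ref{lem.devissage} applies to $\iota$. With Proposition~\ref{prop.braid} this gives the first part of (i). The second part holds because $\fb X$ is basic for both orders of the pair.

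The right adjoint of $\fb$ is the restriction of scalars $\fb_*$, and $\fb_*\fb Y$ is obtained from $Y$ by a free extension of scalars. This gives (ii). Since $\fb_*$ preserves singular Soergel bimodules, the induction of left modules along $\fb$ is precomposition with $\fb_*$. As $\fb_*$ commutes with $\CE$, we get (iii).
\end{proof}

For $g=1$ and the single label $P$, the category is generated by $\CO\{Q_0\mid P\}$, whose endomorphisms after the evaluation are $\CO_P=\CO\{z^N\mid P\}$. So $\fF=\Pi_{(P,\pi)}\,\fI$ is a functor
\[
   \fF\colon D(\CO_P)\otimes\CD^g_\pi\to\CD^{g+1}_{(P,\pi)} .
\]
It adds on the left a strand which carries the maximal number of roots. We write $\fF X$ for $\fF(\CO_P\otimes X)$.

\begin{proposition}\label{prop.full}
\begin{enumerate}
\item $\fF(X_{\bm}B)\cong X_{(N,\bm)}(1\boxtimes B)$.
\item $\fF$ is fully faithful: $\hom(\fF X,\fF Y)=\CO_P\otimes\hom(X,Y)$.
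\item $\fF$ commutes with the crossings of the labels of $\pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the monic specialization, in which $\fI$ sends standard bimodules to standard bimodules and respects the order of the cosets. So it sends flags to flags.

(i) Put $X=X_{\bm}B$ and $X^+=X_{(N,\bm)}(1\boxtimes B)$. Then $\fI X$ is a quotient of $X^+$. The cosets in the support of $X^+$ place at least $N$ roots on $P$. At a generic point of a component with exactly $N$ roots on $P$, the polynomial $P/Q_0$ is prime to $Q$, so the quotient map is an isomorphism there. Modules with flags have no sections of smaller support. Hence the kernel is the step of the flag of $X^+$ formed by the cosets with more than $N$ roots on $P$. Its Soergel resolution only involves such cosets, so it vanishes after the evaluation by Lemmas~\ref{lem.all} and~\ref{lem.finite}.

(ii) Let $Y$ be basic. By (i), $\hom(\fF X,\fF Y)=\ev[H(X^+,\fI Y)]$. A map in $H(X^+,\fI Y)$ factors through $\fI X$, because of the supports. It commutes with the coefficients of $Q_0$, since $Q_0$ is generically the greatest common divisor of $P$ and $Q$ on both modules. Hence
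\[
   H(X^+,\fI Y)=\CO\{Q_0\mid P\}\otimes H(X,Y).
\]
We saw in the proof of Lemma~\ref{lem.finite} that $H(X,Y)$ has a flag. So Lemmas~\ref{lem.devissage} and~\ref{lem.ev} give the claim.

(iii) Let $\pi'$ be the order after the crossing $T$. There are natural maps
\[
   T\fF X=\Pi_{(P,\pi')}\Pi_{(P,\pi)}\fI X\ \longrightarrow\ \Pi_{(P,\pi')}\fI X\ \longleftarrow\ \Pi_{(P,\pi')}\fI\,\Pi_{\pi'}X=\fF TX .
\]
Let $C$ be a Soergel resolution of the twisted bimodule $R_w$ of the crossing. Before the evaluation, the second map is $[\fI(CX)]\to[\fI(R_wX)]$, a quasi-isomorphism by Lemma~\ref{lem.devissage}. By the same lemma $1\boxtimes C$ is a Soergel resolution of $1\boxtimes R_w$. So the source of the first map is $(1\boxtimes C)[\fI X]=[\fI(CX)]$, and the first map is identified with the second.
\end{proof}

\subsection{Two strands}
For $g=1$ the evaluation is the specialization $Q=z^N$, and morphisms can be computed by hand. We use the following case of linkage \cite{PS}.
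\begin{itemize}
\item[(L)] If the conditions $Q\mid F$ and $Q\mid FG$ are both regular sequences, the annihilator of the first ones in $\CO\{Q\mid FG\}$ is a copy of $\CO\{Q\mid F\}$, generated by the resultant of $Q$ and $G$.
\end{itemize}
Indeed this resultant is the determinant of the matrix which relates the two sequences.

Let $g=1$ and $\pi=(P,A)$. The standard modules are
\[
   R_j=\CO\{Q=Q_1Q_2,\ Q_1\mid P,\ Q_2\mid A\}\qquad(\deg Q_1=j,\ \ 0\le j\le N).
\]
Put $\nabla_j=\Pi_\pi R_j$. Note that $\nabla_N=R_N=X_{(N,0)}$.

\begin{lemma}\label{lem.two}
\begin{enumerate}
\item The $\nabla_j$ generate $\CD^1_\pi$. Moreover $\hom(\nabla_j,\nabla_{j'})=0$ for $j>j'$, and $\hom(\nabla_j,\nabla_j)$ is the ring $\bar R_j=R_j\otimes_\kk\BQ$.
\item $\hom(\nabla_N,T_1^2\nabla_N)\cong\tau_A^N\,\bar R_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The flag of $X_{(j,N-j)}$ has the last quotient $R_j$, and its other quotients have larger indices. Also $\Hom(X_{(j,N-j)},R_{j'})$ is $0$ for $j>j'$, because of the supports, and it is $R_j$ for $j=j'$. The claims follow by descending induction on $j$.

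(ii) The module $X=\CO\{Q\mid PA\}$ is basic for both orders. Its flag for the order $(A,P)$ gives a triangle $X'\to X\to T_1\nabla_N$, where $X'$ is a complex of basic modules which place at least one root on $A$. There is no nonzero map from $R_N$ to such a module, so $\hom(\nabla_N,T_1X')=0$. Since $T_1X=X$, we get $\hom(\nabla_N,T_1^2\nabla_N)=\hom(R_N,X)$. Now apply (L): the resultant of $Q$ and $A$ has degree $\tau_A^N$.
\end{proof}

\section{Curved objects and the homology of a plat}\label{sec.curved}

So far the orientations of the strands played no role. They now determine the three gradings, and they allow us to attach a potential to each cup.

\subsection{Curved objects}
From now on a label is either \emph{ascending}, and usually called $U$, or \emph{descending}, and usually called $V$. Let $h$ record the cohomological degree. We regrade everything by the substitutions
\begin{equation}\label{eq.regrade}
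   \tau_U=\tu=s\,q^{N-1},\qquad\tau_V=\td=h^2s^{-1}q^{N-1}.
\end{equation}
A label $P$ which stands for a product $UV$ has $\tau_P=\tu\td$ and counts as descending. We keep the vector of the degrees in the descending labels as an auxiliary grading, the \emph{weight}. The cohomological degree of Section~\ref{sec.functors} will be called the \emph{resolution degree}. The new cohomological degree is the resolution degree plus twice the sum of the entries of the weight.

Let $\ve(F)$ be the coefficient of $z^{N-1}$ in $F$. Then $\ve(UV)$ has degree exactly $h^2$. A \emph{potential} $W$ is a signed sum of elements $\ve(UV)$ or $\ve(P)$.

We choose dg models whose complexes of morphisms are semifree over $S$. Maps between unshifted basic modules have nonnegative degrees in the labels, so we can arrange that these degrees are bounded below in all the complexes which occur.

\begin{definition}
A \emph{$W$-curved object} is an object $X$ together with a formal series $\delta$ of endomorphisms of degree $h$, whose weights are nonnegative and nonzero, such that $d\delta+\delta^2=W$. A morphism $f\colon(X,\delta)\to(X',\delta')$ is a formal series whose weights are bounded below, and its differential is $df+\delta'f-(-1)^{|f|}f\delta$. Curved modules are defined in the same way.
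\end{definition}

The square of this differential is $W'-W$. So $\hom$ is a matrix factorization in general, and a complex when $W=W'$. In the latter case we write $\simeq$ for homotopy equivalence.

Since $\delta$ raises the weight, the usual arguments of homological perturbation converge. We use three standard consequences. Graded $S$-linear functors, their isomorphisms and their exact triangles pass to curved objects. A curved structure on a module can be transferred to a cofibrant resolution. And a filtered map of complexes is a quasi-isomorphism if its leading term is.

For a set $J$ of descending labels, let $X_J$ be obtained from $X$ by keeping only the terms of $\delta$ whose weight vanishes outside $J$.

\begin{lemma}\label{lem.extend}
Let $X$ be a compact curved object, and let $Y$ be a curved object or right module with the same potential. Suppose that $\hom(X_J,Y_J)$ has no cohomology of degree $h$ whose weight outside $J$ is nonnegative and nonzero. Then every closed map $f_0\colon X_J\to Y_J$ of degree zero, and of weight zero outside $J$, is the leading term of a closed map $f\colon X\to Y$. If $f_0$ is a homotopy equivalence, so is $f$.
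\end{lemma}
\begin{proof}
Construct $f$ by induction on the weight outside $J$. At each step the lowest term of its differential is a cocycle of degree $h$ in $\hom(X_J,Y_J)$. It is a coboundary by hypothesis, so it can be removed. If $f_0$ is an equivalence, the filtration by the weight outside $J$ shows that the cone of $f$ has an acyclic complex of endomorphisms.
\end{proof}

\begin{corollary}\label{cor.unique}
Let $X$ be compact, and suppose that $\hom(X,X)$ has no cohomology in negative resolution degrees. Then any two $W$-curved structures on $X$ are homotopy equivalent, and one exists if $W$ is zero in the cohomology of $\hom(X,X)$.
\end{corollary}
\begin{proof}
Uniqueness is the lemma for $J=\emptyset$. The terms of $\delta$ of total weight one are null-homotopies of the terms of $W$. The obstructions in total weight $r\ge2$ have resolution degree $2-2r<0$.
\end{proof}

The next lemma is the reason for introducing the potential. We use the notation of Lemma~\ref{lem.two}, with $P$ standing for a product and $A$ of either kind.

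\begin{lemma}\label{lem.vanish}
An $\ve(P)$-curved object $Z$ of $\CD^1_{(P,A)}$ whose underlying object satisfies $\hom(\nabla_N,Z)=0$ is contractible. So is a cofibrant left module with potential $-\ve(P)$ whose underlying module is acyclic on $\nabla_N$. Both statements persist when free variables are adjoined.
\end{lemma}
\begin{proof}
Lemma~\ref{lem.two}~(i) gives an $S$-linear semiorthogonal decomposition. It writes $Z$, or the left module, as an iterated extension of curved complexes of free modules over the rings $\bar R_j$ with $j<N$. In $\bar R_j$ we have $P=Q_1G$, where $Q_1$ is monic of degree $j$ and the coefficients $g_r$ of $G$ are free variables. So the derivation $\partial=\partial/\partial g_{N-1-j}$ of $\bar R_j$ satisfies $\partial\ve(P)=1$. If $D$ is the matrix of the total differential, then $D^2=\pm\ve(P)$ gives $D\,\partial D+\partial D\,D=\pm1$.
\end{proof}

Since $\ve(P)=0$ in $\bar R_N$, the object $\nabla_N$ has a unique $\ve(P)$-curved structure.

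\begin{proposition}\label{prop.transparent}
$T_1^2\nabla_N\simeq\tau_A^N\,\nabla_N$ as $\ve(P)$-curved objects, by an equivalence which preserves the $A$-degree.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem.two}~(ii) and Corollary~\ref{cor.unique}, the projection of $T_1^2\nabla_N$ to the subcategory generated by $\nabla_N$ is $\tau_A^N\nabla_N$. The cone of the counit is contractible by Lemma~\ref{lem.vanish}.
\end{proof}

\subsection{Plats}
An order of $2g+1$ labels is \emph{admissible} if it consists of $g$ consecutive pairs $\{U_l,V_l\}$, each with an ascending and a descending label in either order, followed by an ascending label. A \emph{plat} is a braid $\beta$ with labeled strands whose bottom order $\pi$ and top order $\pi'$ are admissible. Closing the pairs by cups and caps gives an oriented tangle with one open component. Its closure is a link $L$, in which this component is marked.

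For an admissible order put
\[
   \Omega_\pi=X_{(0,N,0,N,\dots,0,N,0)}\in\CD^g_\pi,\qquad W_\pi=\sum_{l=1}^g\ve(U_lV_l).
\]
By Proposition~\ref{prop.full}~(i), $\Omega_\pi$ is obtained from the module $S$ of the last label, with $g=0$, by applying $g$ times $\fF$ and then $g$ times $\fb$. The first $N$ coefficients of $UV$ form a regular sequence, since they cut out a union of linear spaces of codimension $N$. So Propositions~\ref{prop.operations}~(ii) and~\ref{prop.full}~(ii) give
\begin{equation}\label{eq.end}
   \hom(\Omega_\pi,\Omega_\pi)=S\big/\bigl(z^N\mid U_lV_l\ \text{ for }1\le l\le g\bigr),
\end{equation}
in resolution degree zero. By Corollary~\ref{cor.unique}, $\Omega_\pi$ has a unique $W_\pi$-curved structure. The ring \eqref{eq.end} lies in even cohomological degrees. Hence $\hom\bigl((\Omega_\pi)_J,(\Omega_\pi)_J\bigr)$ has no odd cohomology, for any $J$.

Let $w_\uparrow$, resp.\ $w_\downarrow$, be the sum of the signs of the crossings of $\beta$ between two ascending, resp.\ two descending, strands. Put
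\[
   \bar\Phi_\beta=\tu^{Nw_\uparrow/2}\,\td^{Nw_\downarrow/2}\,\Phi_\beta,\qquad C(\beta)=\td^{-Ng/2}\,\hom\bigl(\Omega_{\pi'},\bar\Phi_\beta\Omega_\pi\bigr).
\]
Then $C(\beta)$ is a matrix factorization of $W_\pi-W_{\pi'}$ over $S$.

\begin{definition}\label{def.homology}
Choose one ascending label on each component of $L$. In $C(\beta)$, set to zero the chosen labels, all the descending labels, and the coefficients of $z^r$ with $r\ge N$ in the other ascending labels. The cohomology of the resulting complex is $\CH_N(\beta)$, and $\CH_N^{i,a,b}(\beta)$ is its part of degree $h^is^aq^b$. We put $\CH_N(L)=\CH_N(\beta)$ for any plat of $L$ whose open component contains a cup.
\end{definition}

Here $i$ and $b$ are integers, and $a$ is an integer or a half-integer. In the proofs it is easier to set \emph{all} the variables to zero. We denote the resulting cohomology by $\tH(\beta)$. Let $\Lambda$ be the exterior algebra on $N$ generators of degrees $h^{-1}\tu q^{-2r}$, $0\le r<N$.

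\begin{lemma}\label{lem.tilde}
The space $\tH(\beta)$ is finite-dimensional, and $\tH(\beta)\cong\CH_N(\beta)\otimes\Lambda^{\otimes(g+1-\mu)}$. In particular $\CH_N(\beta)$ is finite-dimensional and does not depend on the choices.
\end{lemma}
\begin{proof}
Without the curved structures the cohomology at the origin is finite-dimensional, by Lemma~\ref{lem.finite} and Proposition~\ref{prop.braid}. The filtration by the weight gives the first claim.

Let $V$ be paired with $U$ at the bottom and with $U'$ at the top. Differentiate $D^2=W_\pi-W_{\pi'}$ with respect to $v_{N-1-r}$ and set the descending labels to zero. This shows that $u_r-u'_r$ is null-homotopic for $r<N$, by a homotopy which is linear over the remaining variables. Following the components, we see that each of the $N(g+1-\mu)$ variables which survive in Definition~\ref{def.homology} is null-homotopic. Setting such a variable to zero replaces the complex by the cone of a null-homotopic map, which gives the formula. The Poincar\'e polynomial of $\tH(\beta)$ then determines that of $\CH_N(\beta)$. The integers $k_P$ only affect variables which are set to zero.
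\end{proof}

\section{Invariance}\label{sec.invariance}

We show that $\CH_N(\beta)$ does not change when a cup is moved among the other strands, or when a zigzag is inserted. These two facts imply invariance under isotopy.

\subsection{Moving a cup}

\begin{proposition}\label{prop.move}
Let $\kappa$ be a braid between admissible orders $\pi$ and $\pi'$. Suppose that the two strands of one pair bound a narrow band, possibly twisted, and that the other strands do not cross each other. Then $\bar\Phi_\kappa\Omega_\pi\simeq\Omega_{\pi'}$.
\end{proposition}
\begin{proof}
The braid $\kappa$ is a product of three kinds of moves and of their inverses: the half twist of a pair, the loop of a pair around the next strand on its right, and the exchange of two adjacent pairs. Indeed, the loops of a pair around the first strand of another pair and around that whole pair generate the loop around its second strand. We take the three moves with negative crossings.

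\emph{The half twist.} It fixes the underlying object by Proposition~\ref{prop.operations}~(i), and it has $w_\uparrow=w_\downarrow=0$. Corollary~\ref{cor.unique} applies.

\emph{The loop.} Let the pair be the $(l+1)$-st, let $P$ stand for its product, and let $A$ be the next label. Then $\Omega_\pi=\CE\,\fb^{l+1}\fF^l\,\nabla_N$ for a suitable $\CE$, and these functors commute with the crossings of $P$ and $A$. Let $J$ consist of the descending label of the pair. Proposition~\ref{prop.transparent} and Corollary~\ref{cor.unique} give
\[
   (\Phi_\kappa\Omega_\pi)_J\simeq\tau_A^N\,(\Omega_\pi)_J .
\]
The endomorphisms of $(\Omega_\pi)_J$ have no odd cohomology, so Lemma~\ref{lem.extend} gives $\Phi_\kappa\Omega_\pi\simeq\tau_A^N\Omega_\pi$. The strand $A$ crosses twice the strand of the pair which has the same kind, so $\bar\Phi_\kappa=\tau_A^{-N}\Phi_\kappa$.

\emph{The exchange.} Take $g=2$ and two labels $P,P'$ which stand for products. By Lemma~\ref{lem.finite} the category is generated by $X=X_{(N,N)}$. By Proposition~\ref{prop.full} the endomorphisms of $X$ form the polynomial ring $\CO_P\otimes\CO_{P'}$. So $T_1X$ is a perfect complex over this ring whose endomorphism complex is the ring itself. Its minimal free resolution has rank one, that is, $T_1X\cong aX$ for a monomial $a$.

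By symmetry, after \eqref{eq.regrade} the monomial is the same for the opposite order. Applying $\fE$ to Proposition~\ref{prop.transparent} gives $a^2X\simeq\tau_{P'}^NX$ as $\ve(P)$-curved objects. The only homogeneous units of the polynomial ring are the constants, so $a=(\tu\td)^{N/2}$. This is cancelled by the normalization, since the exchange has $w_\uparrow=w_\downarrow=-1$. Finally $\Omega_\pi=\CE\,\fb^{l+2}\fF^lX$, and Corollary~\ref{cor.unique} applies.
\end{proof}

\subsection{Stabilization}
Let $\beta$ be a plat whose first bottom label $U$ is ascending. Take a new ascending label $U'$ and a new descending label $V$. The \emph{stabilization} $\beta^+$ has the bottom order $\pi^+=(V,U,U',\dots)$, in which $U'$ takes the place that $U$ had in $\pi$. It begins with $\sigma_2^{-1}$ followed by $\sigma_1^{-1}$, which lead to the order $(U',V,U,\dots)$, and it continues with $\beta$ on the last $2g+1$ strands. So a zigzag $U',V,U$ has been inserted at the bottom of the strand $U$.

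\begin{proposition}\label{prop.stab}
$\tH(\beta^+)\cong\tH(\beta)\otimes\Lambda$. Hence $\CH_N(\beta^+)\cong\CH_N(\beta)$.
\end{proposition}
\begin{proof}
We first compute the effect of the zigzag on a strand without roots. We then show that adding the other strands and roots does not change the result.

\emph{Step 1: the module of the zigzag.} Let $P$ stand for $U'V$. Replace $\CO_P$ by its Koszul resolution, and let $\theta$ be the generator with $d\theta=\ve(P)$. Then $\theta$ makes $\fF X$ an $\ve(P)$-curved object, naturally in $X$. Put
\[
   M=\Phi_\beta^{-1}\Omega_{\pi'},\qquad Y=T_1T_2\,\Omega_{\pi^+}.
\]
The object at the top of $\beta^+$ is $\fb\fF\Omega_{\pi'}$, and $\fb\fF$ commutes with $\Phi_\beta$. So, up to its normalizing shift, $C(\beta^+)$ is $\hom(\fb\fF M,Y)$. We study the curved right module
\[
   Z(X)=\hom(\fb\fF X,Y)\big|_{V=0}
\]
over $\CD^g_\pi$, to which the coefficients of $U'$ are adjoined. Let $J=\{V\}$. The part of the potential which involves $V$ has been set to zero, so $Z_J$ is an ordinary dg module.

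\emph{Step 2: the case $g=0$.} Let $Y_0$ be the object $Y$ for $g=0$. By Proposition~\ref{prop.braid} it is $\Pi_{(U',V,U)}\CO\{Q\mid VU\}$. Consider $Z_0=\hom(\fb\nabla_N,Y_0)$, where $\fb\nabla_N=\CO\{Q\mid U'V\}$. The resultant of $Q$ and $U'$ is not a zero divisor on $\CO\{Q\mid VU\}$. So an element of this module is killed by the conditions $Q\mid U'V$ if and only if it is killed by the conditions $Q\mid V$. By (L), the underlying complex of $Z_0$ is $\tu^N\,\CO\{z^N\mid V\}$.

The potential of $Z_0$ is $\sum_{r<N}v_r\,(u_{N-1-r}-u'_{N-1-r})$. By Corollary~\ref{cor.unique}, $Z_0$ is $\tu^N$ times the Koszul factorization of this sum, with odd generators of degrees $h^{-1}\td q^{-2r}$. At $V=0$ only the differences $u_r-u'_r$ remain, and the cohomology lies on the product of all the generators. Therefore
\begin{equation}\label{eq.Z0}
   Z_0\big|_{V=0}\simeq\tu^N\prod_{r<N}\bigl(h^{-1}\td q^{-2r}\bigr)\,\Kos=(\tu\td)^{N/2}\,\Kos ,
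\end{equation}
where $\Kos$ is the Koszul resolution of $\CO\{z^N\mid U-U'\}$.

\emph{Step 3: the other strands.} Let $\CE$ be the composite which produces $\Omega_\pi$ from the module $S$ of its first label. By Propositions~\ref{prop.operations} and~\ref{prop.full} and Corollary~\ref{cor.unique}, we have $\CE\nabla_N\simeq\fF\Omega_\pi$ and $\CE Y_0\simeq Y_J$. For compact $X$, applying $\fF$ and $\CE$ and composing gives a map
\[
   \psi\colon\hom(X,\Omega_\pi)\otimes\hom(\nabla_N,-)\to\hom(\fF X,\CE-)
\]
of left modules over $\CD^1_{(P,U)}$ with potential $-\ve(P)$. The tensor product is over the coefficients of $U$. By Proposition~\ref{prop.full}~(ii), the underlying map is a quasi-isomorphism on $\nabla_N$. So a cofibrant resolution of the cone of $\psi$ is contractible, by Lemma~\ref{lem.vanish}.

It remains contractible after induction along $\fb$, after evaluation on the curved object $Y_0$, and after setting $V=0$. By Proposition~\ref{prop.operations}~(iii), the induced module resolves the cone of the analogous map from $\hom(X,\Omega_\pi)\otimes\hom(\fb\nabla_N,-)$ to $\hom(\fb\fF X,\CE-)$. We conclude that
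\[
   \hom(X,\Omega_\pi)\otimes Z_0\big|_{V=0}\longrightarrow Z_J(X)
\]
is a quasi-isomorphism. It is natural in $X$. By \eqref{eq.Z0}, $Z_J$ is therefore represented by $(\tu\td)^{N/2}\,\Omega_\pi\otimes\Kos$.

\emph{Step 4: the other potentials.} The potential of $Z$ is $W_\pi$ with $U$ replaced by $U'$. We give this potential to $\Omega_\pi\otimes\Kos$ by adding one term to the curved structure of $\Omega_\pi$: a combination of the generators of $\Kos$ whose coefficients are those of the label paired with $U$ in $\pi$. By \eqref{eq.end}, the endomorphisms of $\Omega_\pi\otimes\Kos$ have no cohomology in negative resolution degrees. So Lemma~\ref{lem.extend} extends the quasi-isomorphism of Step~3 to a closed map
\[
   (\tu\td)^{N/2}\,\Omega_\pi\otimes\Kos\longrightarrow Z .
\]
Evaluate it on $M$ and set all the variables to zero. We obtain a quasi-isomorphism, because the leading term is one. At the origin the added term vanishes and $\Kos$ becomes $\Lambda$. Finally, passing from $\beta$ to $\beta^+$ lowers $w_\uparrow$ by one and raises $g$ by one, so the normalization cancels the shift $(\tu\td)^{N/2}$.
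\end{proof}

\subsection{Isotopies}

\begin{proposition}\label{prop.invariance}
Let two plats, each with a cup on its open component, represent isotopic oriented links with a marked component. Then their homologies $\CH_N$ are isomorphic.
\end{proposition}
\begin{proof}
The two tangles in $\mathbb R^2\times[0,1]$ are isotopic relative to their ends. Call a position of the tangle \emph{good} if the height is a Morse function on it and the open component has a minimum.

In a good position choose disjoint narrow monotone bands, which we call \emph{tethers}, from the minima to the bottom and from the maxima to the top. They end on the left of the ends of the tangle. Pulling the critical points along the tethers gives a plat. Changing the tether of one minimum only changes the position of one pair of parallel strands in the lower part of the braid. So it multiplies the braid at the bottom by a braid $\kappa$ as in Proposition~\ref{prop.move}. For a maximum the same happens at the top, and we use $\hom(\Omega,\bar\Phi_\kappa-)=\hom(\bar\Phi_\kappa^{-1}\Omega,-)$.

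Two systems of tethers can be made disjoint and then exchanged one tether at a time. So $\CH_N$ depends only on the good position. Tethers can be carried along a small isotopy, so $\CH_N$ is constant along every isotopy through good positions.

A generic isotopy also contains finitely many births and deaths of a small zigzag. Suppose that the position without the zigzag is good. The zigzag can be slid along its component through good positions. It passes a critical point because, of three consecutive critical points in a small ball, either the first two or the last two can be regarded as the zigzag. Slide it to the ascending branch just above a minimum. Then bring the rest of the tangle into plat position, with this branch as the first strand at the bottom. For suitable tethers the two plats are $\beta$ and $\beta^+$, and Proposition~\ref{prop.stab} applies.

It remains to ensure that the open component always has a minimum. For this, first add a zigzag near the top end of both tangles, which we have just shown to be allowed. Then keep this zigzag fixed during the isotopy.
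\end{proof}

The plat with one strand has $C(\beta)=S$. By Proposition~\ref{prop.stab}, the homology of the unknot is therefore $\BQ$, in degree $(0,0,0)$.

\section{The Euler characteristic}\label{sec.euler}

We identify the Euler characteristic with a matrix coefficient of a braid, first for Kac modules with large integral parameters. We then interpolate to the parameters for which the descending strands carry the dual of the module of the ascending ones.

By Proposition~\ref{prop.move} we may assume that all the pairs are ordered as $(U,V)$. Regard $\tu$ and $\td$ as independent variables for the moment. Let $f_\beta(\tu,\td,q)$ be the graded Euler characteristic of $\hom(\Omega_{\pi'},\Phi_\beta\Omega_\pi)\otimes_S\BQ$, without the curved structures. It is a Laurent polynomial which does not depend on the $k_P$. The curved structures do not change the Euler characteristic. So that of $\tH(\beta)$ is obtained from $f_\beta$ by \eqref{eq.regrade} with $h=-1$, and by the normalizing monomial.

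\subsection{Integral parameters}
Let $e_1,\dots,e_N$ be the even basis vectors and $e_0$ the odd basis vector of the vector representation of $U_q\mathfrak{gl}(N|1)$. The Hecke algebra acts on its tensor powers by intertwiners. We let the generator $[R_\rho]$, whose eigenvalues are $1$ and $-q^2$, act so that it fixes $e_0\otimes e_0$. Replacing the coproduct by its opposite if necessary, we may assume that it sends $e_a\otimes e_0$ to a multiple of $e_0\otimes e_a$ for $a\ge1$.

The tensors of length $k\ge N$ fixed by all the generators form the Kac module $\Kac_k$ of dimension $2^N$ \cite{QS}. It has one basis vector for each set of even letters. By \cite{Wil}, classes of singular Soergel bimodules act as intertwiners between tensor products of these modules. The class $[R_w]$ of a crossing acts as the braiding $\Kac_k\otimes\Kac_l\to\Kac_l\otimes\Kac_k$, normalized to fix the tensor without even letters.

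Let $\xi\in\Kac_N^{\otimes g}\otimes\Kac_{d-m}$ be the basis vector which has all the even letters in each of the first $g$ factors and none in the last one. Let $\xi^*$ be the dual basis vector.

\begin{lemma}\label{lem.form}
In the monic specialization, the graded Euler characteristic of $\hom(X,Y)$, for $X,Y\in\CP^g_\pi$, is $\xi^*(X^\vee Y\xi)$ times the graded dimension of $R^{(d-m)}$.
\end{lemma}
\begin{proof}
Expand $X^\vee Y$ in standard bimodules. By the proof of Lemma~\ref{lem.finite}, only the cosets contained in $S_m\times S_{d-m}$ contribute to $\hom(X,Y)$, each through $\ev$. They make the same contribution to the matrix coefficient. Indeed, thick bimodules vanish on tensors of even letters, since the $(N+1)$-st exterior power of an $N$-dimensional space is zero. By Lemma~\ref{lem.ev}, a class of $\CB_g$ therefore acts on the first $g$ factors of $\xi$ as $\ev$ does.

An element of any other coset is an element of $S_m\times S_{d-m}$ followed by a nontrivial shuffle, with additive lengths. The shuffle moves a letter $e_0$ into the first $m$ positions. So the coefficient of $\xi$ vanishes.
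\end{proof}

Give the degree $k$ to the ascending labels and the degree $l$ to the descending ones. Let $\mathrm{cup}\in\Kac_k\otimes\Kac_l$ be the vector of the summand $\Kac_{k+l}$ which has all the even letters. Let $\mathrm{cap}$ be the projection to this summand followed by the coefficient of this vector. Let $v\in\Kac_k$ be the vector without even letters.

The module $\Omega_\pi$ comes by $\fb^g$ from a basic module for the degrees $(k+l,\dots,k+l,k)$ with no root on the last label, and this module is the same for $\pi$ and $\pi'$. There is only one way to distribute $gN$ even letters over $g$ factors $\Kac_{k+l}$. So $\Omega_\pi\xi$ is a multiple of $\mathrm{cup}^{\otimes g}\otimes v$, and $\xi^*\Omega_{\pi'}^\vee$ is a multiple of $\mathrm{cap}^{\otimes g}\otimes v^*$. The product of the two multiples is found from the trivial braid, by \eqref{eq.end}. If $\mathsf R_\beta$ is the operator of the braid, Lemma~\ref{lem.form} gives, for all large $k$ and $l$,
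\begin{equation}\label{eq.coefficient}
   f_\beta(q^{2k},q^{2l},q)=c^g\,\bigl\langle\mathrm{cap}^{\otimes g}\otimes v^*,\ \mathsf R_\beta(\mathrm{cup}^{\otimes g}\otimes v)\bigr\rangle,\qquad c=\frac{\prod_{r<N}(1-q^{2(k+l-r)})}{\mathrm{cap}(\mathrm{cup})}.
\end{equation}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
By Lemma~\ref{lem.tilde} and Proposition~\ref{prop.invariance}, only the Euler characteristic remains.

\emph{The cups and the caps.} The modules $\Kac_k$ form a family in which $q^k$ is a variable, and the normalized braidings are Laurent polynomials in $q^k$ and $q^l$. The vector $\mathrm{cup}$ spans a line which is stable under the parabolic subalgebra generated by the even part and by the odd generator which creates an even letter. If $\Kac_k$ is simple, there is at most one such line of this weight. Indeed, it defines an equivariant map from $\Kac_k^*$ to a twist of $\Kac_l$. The first module is generated over the subalgebra by one vector, whose image lies in a weight space of dimension one. The same holds for $\mathrm{cap}$ with the opposite parabolic subalgebra.

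So the two lines depend rationally on $q^k$ and $q^l$, and \eqref{eq.coefficient} is an identity of rational functions. Rescale $\mathrm{cup}$ and $\mathrm{cap}$ so that they are regular and nonzero at the generic point of the locus $q^{k+l}=q^{N-1}$. This locus corresponds to \eqref{eq.regrade} with $h=-1$.

On it $\Kac_k$ and $\Kac_l$ are simple, and $\Kac_l$ has the same weights as the tensor product of $\Kac_k^*$ and of the one-dimensional Berezinian module. So the two are isomorphic. By uniqueness, $\mathrm{cup}$ and $\mathrm{cap}$ become nonzero multiples of the coevaluation and of the evaluation. Hence the bracket in \eqref{eq.coefficient} becomes $\LG^{N,1}(L)$, up to one nonzero scalar for each crossing, cup and cap. For the zigzag, both the bracket and $f_\beta$ are nonzero. So $c$ is regular and nonzero on the locus.

\emph{The scalars.} Let $w'$ be the sum of the exponents of the crossings between strands of different kinds. With Lemma~\ref{lem.tilde} we have obtained the formula of the theorem up to a factor
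\[
   c_0^{\,g}\,c_1^{\,w_\uparrow}\,c_2^{\,w_\downarrow}\,c_3^{\,w'/2},
\]
where the $c_i$ do not depend on $\beta$. One constant suffices for the two types of mixed crossings, because the pattern of the kinds is the same at the top and at the bottom.

This factor is $1$ for all plats of the unknot. A full twist of a pair gives $c_3=1$. The loop of a pair around an ascending strand gives $c_1^2=1$, the exchange of two pairs gives $c_1c_2=1$, and a stabilization gives $c_0=c_1$. Since $g+w_\uparrow+w_\downarrow\equiv\mu-1$ modulo $2$, the factor is $c_1^{\mu-1}$ with $c_1=\pm1$. It only reflects the choice of the sign of the $R$-matrix.

The normalized braiding of $\Kac_k\otimes\Kac_k$ has the eigenvalues $(-1)^jq^{2jk-j(j-1)}$, and it represents a negative crossing. With $q^{2k}=\tu$, a positive crossing of two ascending strands therefore acts in $\bar\Phi_\beta$ with exactly the eigenvalues \eqref{eq.eigen}. So $c_1=1$.
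\end{proof}

\section{Split links and two-bridge knots}\label{sec.examples}

We now prove Theorem~\ref{thm.examples}. For two-bridge knots one cup suffices, so that $g=1$ and the functors can be followed term by term.

\subsection{A split unknot}

\begin{proof}[Proof of Theorem~\ref{thm.examples}~\textup{(ii)}]
Place the unknot on the left of a plat of $L$. This applies $\fb\fF$ to both objects in $C(\beta)$. By Propositions~\ref{prop.operations}~(ii) and~\ref{prop.full}~(ii), the complex is tensored with the Koszul complex of the $N$ conditions $z^N\mid UV$. The new terms of the two curved structures are the same generator $\theta$, so they cancel in the differential. At the origin $\tH$ is thus tensored with an exterior algebra on $N$ generators, while $g+1-\mu$ does not change.
\end{proof}

\subsection{Alternating crossings}
Before the evaluation, the definitions of Section~\ref{sec.soergel} make sense for a single divisor $Q$ of any degree $j$. For two labels $(A,B)$, the flag of $\CO\{Q\mid AB\}$ contains the standard module with $a$ roots on $A$ once, with the shift
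\begin{equation}\label{eq.shift}
   \tau_B^a\,q^{2a(a-j)} .
\end{equation}
Indeed, in the monic specialization the class of this module is the longest Kazhdan--Lusztig element. Its expansion in the standard basis gives the shift $q^{2a(k_B-j+a)}$, for all $k_A$ and $k_B$.

\begin{lemma}\label{lem.rickard}
For the order $(A,B)$, the module $\CO\{Q\mid B\}$ has a Soergel resolution whose term in degree $-c$ is $\tau_B^c\,X_{(c,j-c)}$ for $0\le c\le j$, up to powers of $q$.
\end{lemma}
\begin{proof}
In the monic specialization with $k_A=k_B=j$, the module is the twisted identity bimodule of a crossing. Its Soergel resolution is the Rickard complex, whose term in degree $-c$ is the ladder $X_{(c,j-c)}$ \cite{WW,HRW}. By \eqref{eq.shift}, the flag of $\tau_B^cX_{(c,j-c)}$ contains the standard module with $a$ roots on $A$ only with the shift $\tau_B^a$, up to powers of $q$. So $\CO\{Q\mid B\}$ lies in the subcategory generated by the $q$-shifts of these modules. This determines the shifts.
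\end{proof}

Let $g=1$, with three labels. If a shift of $X_{\bm}$ lies in resolution degree $n$ and has total degree $t$ in the labels, call $n+t-m_1$ its \emph{level}.

\begin{lemma}\label{lem.level}
The functors $T_2$ and $T_1^{-1}$ send $X_{\bm}$ to an iterated extension of shifted modules $X_{\bm'}$ of the same level.
\end{lemma}
\begin{proof}
Let $T_2$ go from the order $(P,B,A)$ to $(P,A,B)$. The module $X_{\bm}$ is given by $P=Q_1G$, by $Q_2\mid GB$, and by a condition on $Q_3$ which does not involve the order. By \eqref{eq.shift}, the middle condition has a flag whose quotients place $a$ roots on $G$ and $m_2-a$ roots on $B$, with the shift $\tau_B^a$. Let $G'$ be what remains of $G$, and resolve each quotient by Lemma~\ref{lem.rickard} for the pair $(G'A,B)$. By \eqref{eq.bracket} and Lemma~\ref{lem.devissage} we may then impose the other two conditions. The terms are copies of $X_{(m_1+a,\,c,\,m_2+m_3-a-c)}$ with $n=-c$ and $t=a+c$. Their level is $-m_1$.

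In the same way $T_1X_{\bm}$ has the terms $X_{(c,\,m_1+m_2-c,\,m_3)}$ with $n=-c$ and $t=c$. To pass to the inverse, consider the duality $\mathbb D=\Hom(-,\CO\{Q\mid PAB\})$. The rings $X_{\bm}$ are complete intersections of the same dimension as $\CO\{Q\mid PAB\}$, and finite over it. So $\mathbb D$ is an anti-equivalence on the basic modules of all orders together. Comparing the degrees of the equations, $\mathbb DX_{\bm}$ is $X_{\bm}$ shifted by the total degree $2m_1+m_2$.

Hence $\mathbb DT_1\mathbb D$ is left adjoint to the crossing $T_1$ in the opposite direction, and so it is its inverse. Its terms on $X_{\bm}$ are $X_{(c,\,m_1+m_2-c,\,m_3)}$ with $n=c$ and $t=-m_1$. Their level is again $-m_1$.
\end{proof}

\subsection{Two-bridge knots}

\begin{proof}[Proof of Theorem~\ref{thm.examples}~\textup{(i)}]
A two-bridge knot has a plat $\beta$ on three strands which is a word in $\sigma_1$ and $\sigma_2^{-1}$. It is the alternating four-plat of a continued fraction with positive entries, cut along its fourth strand, and either orientation occurs because these knots are invertible \cite[Chapter~12]{BZ}. The object $\Omega_\pi=X_{(0,N,0)}$ has level $0$. By Lemma~\ref{lem.level}, $\Phi_\beta\Omega_\pi$ is an iterated extension of shifted modules $X_{\bm}$ of level $0$.

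Since $K$ is a knot, the ascending label $U$ of the bottom pair is not in the top pair. We may choose the curved structure of $\Omega_\pi$ of positive $U$-degree, and that of $\Omega_{\pi'}$ of $U$-degree zero. Filter the complex of $\tH(\beta)$ by the $U$-degree, and then by the terms of the extension. The graded pieces are shifts of the factorizations $\hom(\Omega_{\pi'},X_{\bm})$, taken at the origin.

Let $(P_1,P_2)$ be the top pair. By (L), the underlying complex of such a factorization is a sum of shifts of the module
\[
   \CO\{Q_1Q'=z^N,\ \ P_1=Q_1G,\ \ Q'\mid GP_2\}\qquad(\deg Q_1=m_1).
\]
By Corollary~\ref{cor.unique}, its curved structure is that of a Koszul factorization. Suppose that $m_1<N$. Modulo the conditions $Q_1\mid P_1$, the element $\ve(P_1P_2)$ is the top coefficient of the remainder of $GP_2$ modulo $Q'$. So the potential can be taken as one of the equations, and the factorization is contractible.

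If $m_1=N$, the module is $\CO\{z^N\mid P_1\}$. At the origin it gives an exterior algebra on generators with $n=-1$ and $t=1$. So the whole cohomology has $n+t=N$ before normalization. By \eqref{eq.regrade}, $n+t$ is the sum $i+a$ of the exponents of $h$ and $s$. The generators of $\Lambda$ have $i+a=0$. Hence $\CH_N(K)$ lies on the diagonal $i+a=e$, where
\[
   e=\tfrac N2\,(w_\uparrow+w_\downarrow+1).
\]
The Poincar\'e polynomial now follows from Theorem~\ref{thm.main}, and the dimension from \eqref{eq.alex}.
\end{proof}

\emph{The trefoil.} The right-handed trefoil has the plat $\sigma_2^{-1}\sigma_1\sigma_2^{-1}$, with $w_\uparrow=1$ and $w_\downarrow=0$, so $e=N$. For $N=2$ the value
\[
   \LG(3_1)=1-t_0-t_1+t_0^2+2t_0t_1+t_1^2-t_0^2t_1-t_0t_1^2
\]
of \cite{CHKT} gives the Poincar\'e polynomial of the introduction.

\section*{Conclusion}

Theorem~\ref{thm.main} provides the triply graded theory asked for in \cite{CHKT}. The further properties which are suggested there become questions about $\CH_N$, and they are not proved here. We expect that $\CH_1$ is knot Floer homology. We also expect that replacing $z^N$ by a polynomial with simple roots gives a spectral sequence from $\CH_N$ to $\CH_1^{\otimes N}$, which would categorify \eqref{eq.alex}. It remains to decide whether the genus bound holds for the homology, and whether Theorem~\ref{thm.examples}~(i) extends to all alternating knots. For links, we have not compared the homologies obtained by marking different components.

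\end{document}
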